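\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algorithmic}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem*{infthm}{Informal Theorem}
\newcommand{\I}{\mathcal{I}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\lo}{\mathit{lo}}
\newcommand{\hi}{\mathit{hi}}
\newcommand{\gain}{\mathrm{gain}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Non-Discriminatory Posted Pricing for Subadditive Buyers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A seller with convex production costs posts one price for each of $M$ goods, and buyers with independent random valuations arrive one at a time. Sekar showed that such prices recover a constant fraction of the optimum welfare when the buyers are fractionally subadditive. We extend this guarantee to all subadditive buyers, with a loss that is nearly the best possible. First, a single price and a supply cap per good achieve an $O(\log\log\log M)$-approximation for every convex cost. The best previous factor was $O(\log\log M)$, due to D\"utting, Kesselheim and Lucier, for markets without production. Second, there are markets with two buyers and unit supply in which every price vector loses a factor $\Omega(\log\log\log M/\log\log\log\log M)$. This answers, in the negative, the question of whether static anonymous item prices give a constant-factor prophet inequality for subadditive buyers.
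\end{abstract}

\section{Introduction}

A price tag on each good, the same for every customer, is about the simplest mechanism a seller can run. For fractionally subadditive (XoS) buyers it also performs well. Feldman, Gravin and Lucier~\cite{FGL} proved that static item prices obtain half of the expected optimum welfare when there is one copy of each good. The main theorem of Sekar~\cite{Sekar} carries this over to a seller who produces copies at increasing marginal cost, with all copies of a good sold at one price.

Much less is understood when buyers are only assumed to be subadditive. For this class Sekar obtained a factor $O(\log M)$, where $M$ is the number of goods, in the special case of limited supply. D\"utting, Kesselheim and Lucier~\cite{DKL} later obtained $O(\log\log M)$ for unit supply, and conjectured that item prices can achieve a constant. Constant factors have since been reached by other online allocation rules~\cite{CC,MNP,KMRS}, but the question for item prices has stayed open~\cite{MNP,KMRS}.

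\begin{quote}
\emph{How much welfare can one price per good guarantee when buyers are subadditive and production is costly? Does a constant fraction remain within reach?}
\end{quote}

We determine the answer to the first question up to a lower-order factor: the worst-case approximation ratio is $(\log\log\log M)^{1-o(1)}$. In particular, the answer to the second is no.

\medskip
\noindent\textbf{Market Model.} We work in the model of~\cite{Sekar}. There are $N$ buyers, whose valuations over a set $\I$ of $M$ goods are drawn independently from known distributions. Making $n$ copies of good $i$ costs $C_i(n)$, where $C_i$ is convex. Welfare is the buyers' total value less the cost of production. In an \emph{on the fly} (OTF) mechanism, the seller announces a price and a cap for every good, and makes copies to order until the cap is reached.

\subsubsection*{Challenges: Pricing Without Additive Clauses}
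The prices in~\cite{FGL,Sekar} come from dividing the welfare of an allocation among the goods, by means of XoS clauses. For subadditive valuations such a division can lose a logarithmic factor. The method of~\cite{DKL} avoids this step, but its authors show that it cannot go below $\log\log M$. An impossibility result meets a different obstacle. The goods that a late buyer finds sold out are the ones that earlier buyers chose in their own interest. A hard instance must make this choice harmful at every price vector, although the seller controls the earlier buyers' incentives.

\subsection{Summary of Contributions}

\subsubsection*{Central Result: A Triple-Logarithmic OTF Mechanism}

\begin{infthm}
For subadditive buyers and arbitrary convex production costs, there is an OTF mechanism that is an $O(\log\log\log M)$-approximation to the expected optimum welfare, for every arrival order.
\end{infthm}

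\noindent\textbf{(What is new here?)} The theorem takes the main result of~\cite{Sekar} from XoS to subadditive buyers. Already for unit supply, it improves exponentially on the factor of~\cite{DKL}. The proof uses neither clauses nor an allocation algorithm. We run a binary search for the price at which each good stops selling out, on a grid of only $O(\log\log M)$ prices. On so coarse a grid the search can overshoot badly. We show that, if the search is repeated while the grids are slowly rescaled, the better of two random repetitions overshoots by only a constant factor on average.

\subsubsection*{A Nearly Matching Lower Bound}

\begin{infthm}
There are markets with two subadditive buyers, unit supply and a known arrival order in which every static anonymous item pricing loses a factor $\Omega\big(\frac{\log\log\log M}{\log\log\log\log M}\big)$.
\end{infthm}

In these markets, offering the two buyers different item prices recovers almost all of the optimum. Thus the gain from price discrimination, which is at most a constant for XoS buyers, is unbounded for subadditive buyers.

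\subsubsection*{Extension: XoS Buyers}
Our treatment of production costs also improves the polynomial-time $4$-approximation of~\cite{Sekar} for XoS buyers to the optimal factor $2$, with deterministic integer caps.

\medskip
\noindent\textbf{Remark: Computation and Scope.} For subadditive buyers we compute prices in polynomial time when the seller can simulate the arrivals, for instance when the order is known or uniformly random. Prices that work for all orders at once are shown to exist, but we do not compute them efficiently; the $O(\log\log M)$ prices of~\cite{DKL} have both properties. Our upper and lower bounds differ by a factor $O(\log\log\log\log M)$. The lower bound does not apply to personalized or dynamic item prices.

\subsection{Related Work}

The closest papers are~\cite{Sekar} and~\cite{DKL}. Concurrently with the latter, Zhang~\cite{Zhang} obtained a factor $O(\log M/\log\log M)$. Correa and Cristi~\cite{CC} gave the first constant-factor online allocation rule for subadditive buyers. MacRury et al.~\cite{MNP} made it efficient, and Kroll et al.~\cite{KMRS} improved the factor from $6$ to $4$. Such rules can be implemented with personalized, dynamic bundle prices~\cite{CC,BHKKO}. Our lower bound shows that static anonymous item prices cannot match them.

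Cristi and Zhang~\cite{CZ} and Kroll et al.~\cite{KMRS} prove constant lower bounds, somewhat above $2$, for all online rules. Their instances place XoS buyers ahead of a buyer whose valuation is a covering number, and ours has the same outline. It also relies on digraphs of large girth in which every small set is dominated, which were first shown to exist by Anbalagan et al.~\cite{AHLNVW}, and on small-bias sample spaces~\cite{NN}.

Blum et al.~\cite{BGMS} and Huang and Kim~\cite{HK} study production costs with prices that rise as copies are sold. The correspondence between price and profit in our Lemma~\ref{lem:single} is convex conjugacy, which is central in~\cite{HK}. For XoS buyers with several copies of each good, see~\cite{CDHW,Huang}.

Our upper bound borrows three ideas. The split of welfare into profit and surplus follows~\cite{FGL,Sekar}. A simultaneous binary search on item prices, driven by which items sell, is due to Assadi, Kesselheim and Singla~\cite{AKS}, who use it to learn the prices of~\cite{DKL} without a prior. The gain from squaring a probability by two independent draws appears, in another form, in~\cite{DKL}.

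\section{Model and Preliminaries}

Good $i$ has marginal costs $0\le c_i(1)\le c_i(2)\le\dots\le\infty$, and $C_i(n)=\sum_{r=1}^n c_i(r)$. We discard goods with $c_i(1)=\infty$. \emph{Unit supply} is the case $c_i(1)=0$, $c_i(2)=\infty$.

Buyer $j$ takes at most one copy of each good. Her valuation $v_j:2^{\I}\to\mathbb{R}_{\ge0}$ is monotone, has $v_j(\emptyset)=0$, and is drawn from $F_j$ independently of the others, with $E[v_j(\I)]<\infty$. An allocation $(S_1,\dots,S_N)$ that uses $n_i$ copies of good $i$ has welfare $\sum_j v_j(S_j)-\sum_i C_i(n_i)$. We write $\OPT$ for the expectation of the maximum welfare, and assume $\OPT>0$.

\begin{description}
\item[Subadditive valuations] satisfy $v(S\cup T)\le v(S)+v(T)$ for all $S,T\subseteq\I$.
\item[XoS valuations] are maxima of finitely many non-negative additive functions, called clauses. They are subadditive.
\end{description}

\noindent\textbf{Oracle Access.} A value query returns $v(S)$. A demand query returns a utility-maximizing bundle at given prices. An XoS query, needed only in Section~\ref{sec:xos}, returns a clause that attains $v(S)$.

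\subsubsection*{The Seller's Mechanism}
An OTF mechanism runs as follows.
\begin{enumerate}
\item The seller fixes prices $p_i\ge0$ and integer caps $k_i$ with $C_i(k_i)<\infty$.
\item Buyers arrive one at a time. Each takes a utility-maximizing bundle among the goods that are not \emph{sold out}, that is, whose cap has not been reached.
\item The seller pays for producing the copies that were sold.
\end{enumerate}
An \emph{arrival rule} chooses the next buyer and breaks ties between bundles. It may be randomized, and may depend on the prices and on the valuations of buyers who have already arrived. It may not depend on the valuations of buyers who are yet to arrive.

For a vector $z$ we write $z(T)=\sum_{i\in T}z_i$. We also write $x^+=\max(x,0)$. Logarithms are to base $2$, and asymptotic statements are for large $M$.

\section{On the Fly Mechanism for Subadditive Buyers}\label{sec:upper}

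Define a grid of integers by
\[
\beta_0=0,\qquad \beta_1=4,\qquad \beta_{t+1}=\lfloor\beta_t^{3/2}\rfloor\quad(t\ge1).
\]
Let $R=24M^2$, let $L$ be the least index with $\beta_L\ge R$, and let $K=\lceil\log L\rceil$. Since $\beta_{t+1}\ge\beta_t^{4/3}$, we have $L=O(\log\log M)$ and $K\le\log\log\log M+O(1)$.

\begin{theorem}\label{thm:upper}
Consider any market with subadditive buyers and convex production costs.
\begin{enumerate}
\item (Existence) There are deterministic prices and caps whose OTF mechanism has expected welfare at least $\OPT/(24K)$ under every arrival rule.
\item (Computation) Fix an arrival rule. Given a number $Z$ with $Z\le\OPT\le MZ$, a randomized polynomial-time algorithm that simulates the market $RK$ times outputs prices and caps with expected welfare at least $\OPT/(24K)$ under that rule. The expectation includes the randomness of the algorithm.
\end{enumerate}
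\end{theorem}

A simulation takes one sampled valuation profile and $N$ demand queries, with ties broken as in the arrival rule. A suitable $Z$ is easy to obtain. If good $i$ were the only good, the expected optimum would be $\OPT_i=\sum_{n=1}^N E[(v^{(n)}_i-c_i(n))^+]$, where $v^{(n)}_i$ is the $n$-th largest of the values $v_j(\{i\})$. Subadditivity gives $\max_i\OPT_i\le\OPT\le\sum_i\OPT_i$, so $Z=\frac1M\sum_i\OPT_i$ works. When the $F_j$ have explicit finite supports, $Z$ is computed exactly by value queries and a dynamic program for the order statistics.

The proof of Theorem~\ref{thm:upper} begins with a framework in two parts. The first describes the price and the cap of a good by a single number. The second bounds both the mechanism and the optimum in terms of these numbers. We then give the search procedure and analyze it.

\subsubsection*{Framework, Part 1: Pricing a Good by Its Target Profit}
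For a \emph{target} $z\ge0$, let
\[
p_i(z)=\min_{1\le n\le N}\frac{C_i(n)+z}{n},
\]
and let $k_i(z)$ be the least $n$ that attains the minimum.

\begin{lemma}\label{lem:single}
(a) For all $0\le n\le N$, we have $n\,p_i(z)\le C_i(n)+z$.
(b) Selling $n\le k_i(z)$ copies at price $p_i(z)$ yields non-negative profit. The profit equals $z$ when $n=k_i(z)$.
\end{lemma}
\begin{proof}
Part (a) and the last statement follow from the definition. For $1\le n\le k=k_i(z)$, convexity gives $C_i(n)/n\le C_i(k)/k\le p_i(z)$.
\end{proof}

For a vector of targets $z=(z_i)_{i\in\I}$, let $\mathcal{M}(z)$ be the OTF mechanism with prices $p_i(z_i)$ and caps $k_i(z_i)$.

\subsubsection*{Framework, Part 2: Bounding the Mechanism and the Optimum}
A \emph{trial} is a pair $(z,T)$, where $z$ is a vector of targets and $T\subseteq\I$ is thought of as sold out. Define
\[
u_j(z,T)=E_{v_j\sim F_j}\Big[\max_{S\subseteq\I\setminus T}\Big(v_j(S)-\sum_{i\in S}p_i(z_i)\Big)\Big],
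\]
\[
U(z,T)=\sum_{j=1}^N u_j(z,T),\qquad \Phi(z,T)=z(T)+U(z,T).
\]
These are deterministic, non-negative functions of the trial.

\begin{lemma}\label{lem:welfare}
Under any arrival rule, the expected welfare of $\mathcal{M}(z)$ is at least $E[\Phi(z,T)]$, where $T$ is the random set of goods that are sold out at the end.
\end{lemma}
\begin{proof}
Welfare is the seller's profit plus the buyers' utilities. By Lemma~\ref{lem:single}(b), the profit is at least $z(T)$. Let $T_j\subseteq T$ be the set that is sold out when buyer $j$ arrives. It is independent of $v_j$, so her expected utility is $E[u_j(z,T_j)]$. This is at least $E[u_j(z,T)]$, because $u_j(z,\cdot)$ is non-increasing.
\end{proof}

The next lemma says that a few trials account for the optimum if each good is cheaply available in at least one of them.

\begin{lemma}\label{lem:cover}
Let $(z^1,T^1),\dots,(z^m,T^m)$ be trials and let $y\in\mathbb{R}_{\ge0}^{\I}$. Suppose that for every good $i$, either $y_i\ge\OPT$, or there is an $r$ with $i\notin T^r$ and $z^r_i\le y_i$. Then
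\[
\OPT\le\sum_{r=1}^m U(z^r,T^r)+y(\I).
\]
\end{lemma}
\begin{proof}
The claim is trivial if some $y_i\ge\OPT$. Otherwise, partition $\I$ into sets $G_1,\dots,G_m$ so that every $i\in G_r$ has $i\notin T^r$ and $z^r_i\le y_i$. Fix a valuation profile and an optimal allocation $(O_1,\dots,O_N)$, which uses $n_i$ copies of good $i$. Lemma~\ref{lem:single}(a) gives $-C_i(n_i)\le y_i-n_i\,p_i(z^r_i)$ for $i\in G_r$. Together with subadditivity, this yields
\[
\sum_j v_j(O_j)-\sum_i C_i(n_i)\le\sum_r\sum_j\Big(v_j(O_j\cap G_r)-\sum_{i\in O_j\cap G_r}p_i(z^r_i)\Big)+y(\I).
\]
The set $O_j\cap G_r$ avoids $T^r$, so the term in parentheses has expectation at most $u_j(z^r,T^r)$.
\end{proof}

\subsubsection*{An Algorithm That Searches for Targets}
Algorithm~\ref{alg:search} proposes target vectors, and receives a set $T\subseteq\I$ in response to each. For now the responses are arbitrary. Each good $i$ has a scale $w_i$. In every round the algorithm runs a binary search over the targets $w_i\beta_0,\dots,w_i\beta_L$, for all goods at once. It then raises each scale by a $1/R$ fraction of the lower target at which that good's search ended.

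\begin{algorithm}[htbp]
\caption{Repeated binary search on a coarse grid}\label{alg:search}
\begin{algorithmic}[1]
\STATE $w^1_i\gets Z/(24M)$ for all $i\in\I$
\FOR{rounds $s=1,\dots,R$}
\STATE $(\lo_i,\hi_i)\gets(0,L)$ for all $i$
\FOR{$K$ steps}
\STATE $m_i\gets\lfloor(\lo_i+\hi_i)/2\rfloor$ and $z_i\gets w^s_i\beta_{m_i}$ for all $i$
\STATE Propose $z$, receive $T$, and record the trial $(z,T)$
\STATE For each $i$ with $\hi_i-\lo_i\ge2$: set $\lo_i\gets m_i$ if $i\in T$, and $\hi_i\gets m_i$ otherwise
\ENDFOR
\STATE $y^s_i\gets w^s_i\beta_{\hi_i}$ and $w^{s+1}_i\gets w^s_i(1+\beta_{\lo_i}/R)$ for all $i$
\ENDFOR
\end{algorithmic}
\end{algorithm}

\begin{claim}\label{clm:average}
Whatever the responses, the average of $\Phi(z,T)$ over the $RK$ recorded trials is at least $\OPT/(24K)$.
\end{claim}

We first note three facts about the end of round $s$.
\begin{enumerate}
\item[(F1)] We have $\hi_i=\lo_i+1$, since $2^K\ge L$. In particular $\beta_{\lo_i}<R$, so $w^s_i\le w^{s+1}_i\le2w^s_i$.
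\item[(F2)] If $\lo_i>0$, some trial of the round had $i\in T$ and $z_i=w^s_i\beta_{\lo_i}$. As $\beta_0=0$, it follows that $w^{s+1}(\I)-w^s(\I)\le\frac1R\sum z(T)$, where the sum is over the trials of the round.
\item[(F3)] If $\hi_i<L$, some trial of the round had $i\notin T$ and $z_i=y^s_i$. If $\hi_i=L$, then $y^s_i\ge w^1_iR=MZ\ge\OPT$.
\end{enumerate}
By (F2), profit pays for the growth of the scales. By (F3), Lemma~\ref{lem:cover} applies to $y^s$. The average of $y^s_i$ over the rounds may be far larger than the scale of good $i$, but the minimum over two rounds is well behaved.

\begin{lemma}\label{lem:two}
Fix a run of the algorithm, and let $s,s'$ be independent and uniform in $\{1,\dots,R\}$. For every good $i$,
\[
E_{s,s'}\big[\min(y^s_i,y^{s'}_i)\big]\le12\,w^{R+1}_i.
\]
\end{lemma}
\begin{proof}
Drop the subscript $i$ and let $W=w^{R+1}$. A round that ends with $\lo=0$ has $y^s=4w^s\le4W$. In any other round $\beta_{\hi}\le\beta_{\lo}^{3/2}$, so by (F1),
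\[
(y^s)^{2/3}\le(w^s)^{2/3}\beta_{\lo}=R\,\frac{w^{s+1}-w^s}{(w^s)^{1/3}}\le2^{1/3}R\int_{w^s}^{w^{s+1}}x^{-1/3}\,dx.
\]
The sum of $(y^s)^{2/3}$ over these other rounds is therefore at most $2^{1/3}\cdot\frac32RW^{2/3}\le2RW^{2/3}$. By Markov's inequality, $\Pr_s[y^s>xW]\le2x^{-2/3}$ for all $x\ge4$. Since $s$ and $s'$ are independent,
\[
\frac{E[\min(y^s,y^{s'})]}{W}=\int_0^\infty\Pr_s[y^s>xW]^2\,dx\le4+\int_4^\infty4x^{-4/3}\,dx=4+\frac{12}{4^{1/3}}<12.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Claim~\ref{clm:average}]
For any two rounds $s,s'$, (F3) lets us apply Lemma~\ref{lem:cover} to their $2K$ trials, listed twice if $s=s'$, with $y_i=\min(y^s_i,y^{s'}_i)$. Average over $s$ and $s'$, and use Lemma~\ref{lem:two} and then (F2). With sums running over all $RK$ trials,
\[
\OPT\le\frac2R\sum U(z,T)+12\,w^{R+1}(\I)\le\frac2R\sum U(z,T)+\frac Z2+\frac{12}R\sum z(T).
\]
Since $Z\le\OPT$, we get $\frac{12}{R}\sum\Phi(z,T)\ge\OPT/2$, which is the claim.
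\end{proof}

\subsubsection*{Final Step: Choosing the Responses}
\begin{proof}[Proof of Theorem~\ref{thm:upper}]
For part 1, take $Z=\OPT$ and answer each proposal $z$ with a set $T$ that minimizes $\Phi(z,T)$. By Claim~\ref{clm:average}, some proposal $z$ has $\min_T\Phi(z,T)\ge\OPT/(24K)$. By Lemma~\ref{lem:welfare}, $\mathcal{M}(z)$ has at least this expected welfare under every arrival rule.

For part 2, answer each proposal $z$ by simulating $\mathcal{M}(z)$ with fresh randomness and returning the sold-out set $T$. Output $\mathcal{M}(z)$ for a uniformly random one of the $RK$ proposals. Each proposal $z$ is determined by the earlier simulations. Conditioned on those, Lemma~\ref{lem:welfare} shows that the expectation of $\Phi(z,T)$ is at most the expected welfare of $\mathcal{M}(z)$. The expected welfare of the output is thus at least the expected average of $\Phi$ over the trials, and Claim~\ref{clm:average} applies.
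\end{proof}

\section{A Lower Bound for Non-Discriminatory Prices}\label{sec:lower}

We now show that the dependence on $M$ cannot be removed. The symbols $K$, $L$ and $\beta_t$ are redefined in this section.

\begin{theorem}\label{thm:lower}
For every integer $K\ge2$ there is an $M_0$, with $\log\log\log M_0=O(K\log K)$, such that for every $M\ge M_0$ there is a unit-supply market with $M$ goods and two buyers that has the following properties.
\begin{enumerate}
\item The first buyer to arrive has a random XoS valuation. The second has a fixed subadditive valuation.
\item $\OPT\ge K$, but every OTF mechanism has expected welfare at most $3$, however ties are broken.
\end{enumerate}
Hence static anonymous item prices, even if randomized, cannot guarantee a factor better than $\Omega(\log\log\log M/\log\log\log\log M)$.
\end{theorem}

\noindent\textbf{Discussion.} Each good will be a string made of many almost independent blocks. A price vector can be noticeably correlated with only a few blocks. The clauses of the first buyer reward her for identifying these blocks, and then lead her to buy goods according to another block, one that dominates them in a fixed digraph. The digraph has no short cycles. Any $K$ price vectors can therefore be ordered so that each is almost independent of the blocks used against it and against the later ones. This will imply that no $K$ affordable sets of leftover goods cover $\I$. The second buyer can then value $\I$ at $K$, and every such set at no more than $1$.

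\subsection{The Market}
Set
\[
L=(16K)^K,\qquad \beta_t=16^{(3K)^t}\quad(0\le t\le L),\qquad B=\beta_L.
\]
Note that $\beta_{t+1}=\beta_t^{3K}$, that $\sum_t1/\beta_t\le1/8$, and that $B\ge16^L\ge100K^2(L+1)$. The other parameters are
\[
\tau=B^{-2K-1},\quad d=\frac8{\tau^2},\quad \sigma=\frac1{dB^2},\quad \eta=\sigma^2\tau,\quad \varepsilon=\frac{\eta^2}2,\quad Q=\frac B{\eta^2},\quad \ell=(L+1)dK.
\]
All but $\ell$ are integer powers of two, and all lie between $B^{-O(K)}$ and $B^{O(K)}$. Let $b=\log(1/\sigma)$. The next two lemmas are proved in the Appendix.

\begin{lemma}\label{lem:digraph}
There is a digraph on a set $V$ of at most $2^{K\ell^{K+1}}$ vertices that has no closed directed walk of length $1,\dots,K$, and in which every set of at most $\ell$ vertices is contained in the out-neighborhood $\Gamma(u)$ of some vertex $u$.
\end{lemma}

\noindent\textbf{The goods.} A \emph{block} is a pair $h=(u,q)\in H:=V\times\{1,\dots,Q\}$, and we call $u$ its vertex. Each good $i$ carries a string $x_h(i)\in\{\pm1\}^b$ for every block $h$. A \emph{character} is the product of a subset of these $|H|b$ coordinates, and two characters are distinct if their subsets differ. The empty subset gives the \emph{trivial} character $1$. A character \emph{involves} the blocks that its subset meets, and its \emph{degree} is the number of those blocks. For functions $f,g$ on $\I$, let $\ip fg=\frac1M\sum_if(i)g(i)$.

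\begin{lemma}\label{lem:bias}
There is an $M_0=B^{O(K^2)}$ such that, for every $M\ge M_0$, the strings can be chosen with the following properties.
\begin{enumerate}
\item[(a)] Every non-trivial character $\chi$ of degree at most $2K+2$ has $|\ip{\chi}{1}|\le\varepsilon$.
\item[(b)] For all $f:\I\to[-1,1]$ and all distinct characters $\chi_1,\dots,\chi_n$ of degree at most $K+1$,
\[
\frac1n\sum_{r=1}^n|\ip{f}{\chi_r}|\le\sqrt{1/n+\varepsilon}.
\]
\end{enumerate}
\end{lemma}

Fix such strings. Since $\log\log B=O(L\log K)$, we have $\log\log\log M_0=O(K\log K)$.

A \emph{subcube} of $\{\pm1\}^b$ is obtained by fixing some coordinates. Choose pairwise disjoint subcubes $P_t$ of density $\beta_t^{-2}$ and $A_{t,r}$ of density $\sigma$, for $0\le t\le L$ and $1\le r\le d$. They exist by Kraft's theorem on prefix codes, since the densities are powers of two, are at least $2^{-b}$, and sum to less than $1$.

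For a subcube $P$ of density $\delta$, let $\one_{P,h}$ be the indicator of the goods with $x_h(i)\in P$. Expanding it as a product over the fixed coordinates gives
\begin{equation}\label{eq:subcube}
\one_{P,h}=\delta\Big(1+\sum_\chi\pm\chi\Big),
\end{equation}
where the sum has $1/\delta-1$ characters, each involving the block $h$ and no other.

\medskip
\noindent\textbf{The first buyer.} Her type $q$ is uniform in $\{1,\dots,Q\}$. A \emph{list} $\Psi=(\psi_{t,r})$ specifies, for each $0\le t\le L$, a sequence $\psi_{t,1},\dots,\psi_{t,d}$ of distinct characters of degree at most $K$, each multiplied by a sign. A list involves at most $\ell$ blocks. For every list, fix a vertex $u(\Psi)$ such that $\Gamma(u(\Psi))$ contains the vertices of all these blocks. With $h=(u(\Psi),q)$, define
\[
e_t=\one_{P_t,h}+\sum_{r=1}^d\one_{A_{t,r},h}\,\frac{1+\psi_{t,r}}2,\qquad a_{\Psi,q}=\sum_{t=0}^L\beta_te_t,\qquad v_1^q(S)=\max_\Psi\ip{a_{\Psi,q}}{\one_S}.
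\]
The functions $e_t$ take values in $\{0,1\}$ and have disjoint supports. The digraph has no loops, so no character in $\Psi$ involves $h$. The valuation $v_1^q$ is XoS. By~\eqref{eq:subcube} and Lemma~\ref{lem:bias}(a), each of our subcubes, of density $\delta$, satisfies $\ip{\one_{P,h}}{1}\le\delta+\varepsilon\le2\delta$. Hence
\begin{equation}\label{eq:small}
v_1^q(\I)\le2\sum_t1/\beta_t+2(L+1)d\sigma B\le1.
\end{equation}

\noindent\textbf{The second buyer.} We describe prices by a function $p:\I\to[0,\infty]$, where good $i$ costs $p(i)/M$. An infinite price stands for a cap of zero. A bundle $S$ costs $\ip{p}{\one_S}$, with the convention $0\cdot\infty=0$. Define
\[
\varphi^p_t=(1-p/\beta_t)^+,\qquad T(p,h)=\bigcup_{t=0}^L\{i:\ x_h(i)\in P_t\text{ and }p(i)<\beta_t\}.
\]
The functions $\varphi^p_t$ take values in $[0,1]$ and are non-decreasing in $t$.

A pair $(p,h)$ with $h=(u,q)$ is \emph{regular} if $|\ip{\varphi^p_t}{\chi}|\le\tau$ for every $t$ and every character $\chi$ of degree at most $K$ that involves a block whose vertex is outside $\Gamma(u)$. A set $S\subseteq\I$ is \emph{light} if there is a regular pair $(p,h)$ with
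\[
S\cap T(p,h)=\emptyset\qquad\text{and}\qquad\ip{p}{\one_S}\le K.
\]
Let $v_2(S)$ be the least number of light sets needed to cover $S$, or $K$ if that number exceeds $K$ or no cover exists. This valuation is monotone and subadditive, and $v_2(\emptyset)=0$. It does not depend on the posted prices or on the first buyer's type.

\subsection{What the First Buyer Purchases}

\begin{lemma}\label{lem:first}
Fix any prices $p$. With probability at least $1-1/K$ over $q$, every utility-maximizing bundle of the first buyer contains $T(p,h)$ for some block $h$ such that $(p,h)$ is regular.
\end{lemma}
\begin{proof}
Write $\varphi_t=\varphi^p_t$. Call a type $q$ \emph{bad} if $|\ip{\varphi_t}{\chi}|>\eta$ for some $t$ and some character $\chi$ of degree at most $K+1$ that involves a block of the form $(u,q)$. Lemma~\ref{lem:bias}(b) with $n=2/\eta^2$ shows that, for each $t$, fewer than $2/\eta^2$ characters of degree at most $K+1$ satisfy this inequality. So at most $2(L+1)(K+1)/\eta^2\le Q/K$ types are bad. Fix a type $q$ that is not bad.

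The largest utility that can be obtained with the clause of a list $\Psi$ is
\[
\gain(\Psi)=\ip{(a_{\Psi,q}-p)^+}{1}=\sum_t\beta_t\ip{\varphi_t}{e_t}.
\]
Let $h=(u(\Psi),q)$, and recall that no $\psi_{t,r}$ involves $h$. By~\eqref{eq:subcube}, each of the functions
\[
\one_{P_t,h}-\beta_t^{-2}\qquad\text{and}\qquad(\one_{A_{t,r},h}-\sigma)\,\frac{1+\psi_{t,r}}2
\]
is a combination of characters of degree at most $K+1$ that involve $h$, with coefficients of total absolute value at most $1$. Its inner product with $\varphi_t$ is thus at most $\eta$ in absolute value. Replacing every subcube indicator by its density therefore changes the gain by at most $(L+1)B(d+1)\eta\le dB^2\eta=\sigma\tau$. That is, for a number $\gamma$ that does not depend on $\Psi$,
\begin{equation}\label{eq:gain}
\Big|\gain(\Psi)-\gamma-\frac\sigma2\sum_{t,r}\beta_t\ip{\varphi_t}{\psi_{t,r}}\Big|\le\sigma\tau.
\end{equation}

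Now let $S$ be a utility-maximizing bundle, let $\Psi$ be a list whose clause attains $v_1^q(S)$, and let $h=(u(\Psi),q)$. The utility of $S$ is $\ip{a_{\Psi,q}-p}{\one_S}\le\gain(\Psi)$, and it is at least the gain of every list. Hence $\Psi$ maximizes the gain, and $S$ contains every good with $a_{\Psi,q}(i)>p(i)$. In particular, $S\supseteq T(p,h)$.

Suppose that $(p,h)$ is not regular. Then $|\ip{\varphi_t}{\chi}|>\tau$ for some $t$ and some $\chi$ of degree at most $K$ that involves a block whose vertex is outside $\Gamma(u(\Psi))$. By the choice of $u(\Psi)$, the character $\chi$ does not occur in $\Psi$. By Lemma~\ref{lem:bias}(b), some $r$ has $|\ip{\varphi_t}{\psi_{t,r}}|\le\sqrt{2/d}=\tau/2$. Replace $\psi_{t,r}$ by $\chi$, with the sign that makes its inner product with $\varphi_t$ positive. This gives a list $\Psi'$. Applying~\eqref{eq:gain} to both lists, and using $\beta_t\ge16$, we get
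\[
\gain(\Psi')-\gain(\Psi)\ge\frac\sigma2\cdot16\cdot\frac\tau2-2\sigma\tau>0.
\]
This contradicts the maximality of $\Psi$.
\end{proof}

\subsection{What Is Left for the Second Buyer}

\begin{lemma}\label{lem:second}
No $K$ light sets cover $\I$. Consequently $v_2(\I)=K$.
\end{lemma}
\begin{proof}
Suppose that light sets $S_1,\dots,S_K$, not necessarily distinct, cover $\I$. Let $(p_j,h_j)$ be a regular pair that witnesses the lightness of $S_j$, and let $g_1,\dots,g_m$ be the distinct blocks among $h_1,\dots,h_K$.

Draw an arc from one of these blocks to another when there is an arc between their vertices in the same direction. By Lemma~\ref{lem:digraph} this relation has no cycles or loops. So we can number the blocks in such a way that, for all $k'\ge k$, the vertex of $g_{k'}$ is not an out-neighbor of the vertex of $g_k$. Let
\[
J_k=\{j:h_j=g_k\},\qquad f^k_t=\sum_{j\in J_k}\varphi^{p_j}_t.
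\]

\noindent\textbf{(Part I: Weights.)} We will choose nested intervals $[0,L]=[s_0,t_0]\supseteq\dots\supseteq[s_m,t_m]$ with integer endpoints and $t_k-s_k=(16K)^{K-k}$. They define non-negative weights on the goods by
\[
G_0=1,\qquad G_k=G_{k-1}\cdot\beta_{s_k}^2\one_{P_{s_k},g_k}.
\]
The following two estimates hold for any choice of the intervals. By~\eqref{eq:subcube}, $G_k$ is $1$ plus a sum of fewer than $B^{2K}$ signed non-trivial characters in the blocks $g_1,\dots,g_k$. Lemma~\ref{lem:bias}(a) gives
\begin{equation}\label{eq:mass}
|\ip{G_k}{1}-1|\le B^{2K}\varepsilon\le1/B.
\end{equation}
Moreover, $G_m-G_{k-1}$ is the sum of those terms of $G_m$ that involve at least one of $g_k,\dots,g_m$. By regularity and our numbering of the blocks,
\begin{equation}\label{eq:later}
|\ip{\varphi^{p_j}_t}{G_m-G_{k-1}}|\le B^{2K}\tau=1/B\qquad\text{for all }j\in J_k\text{ and all }t.
\end{equation}

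\noindent\textbf{(Part II: Intervals.)} Suppose the intervals up to $[s_{k-1},t_{k-1}]$ have been chosen, so that $G_{k-1}$ is known. The function $t\mapsto\ip{f^k_t}{G_{k-1}}$ is non-decreasing, and by~\eqref{eq:mass} its values lie in $[0,2|J_k|]$. Cut $[s_{k-1},t_{k-1}]$ into $16K$ equal intervals. Let $[s_k,t_k]$ be one on which this function grows by at most $|J_k|/(8K)$.

Once all intervals are chosen, put $\Delta=\sum_{k=1}^m(f^k_{t_k}-f^k_{s_k})\ge0$. By~\eqref{eq:later} and $\sum_k|J_k|=K$,
\[
\ip{\Delta}{G_m}\le\sum_{k=1}^m\Big(\frac{|J_k|}{8K}+\frac{2|J_k|}B\Big)=\frac18+\frac{2K}B\le\frac16.
\]
Let $Y$ be the set of goods with $G_m(i)>0$ and $\Delta(i)<1/2$. By Markov's inequality and~\eqref{eq:mass}, $\ip{G_m}{\one_Y}\ge1-1/B-1/3\ge1/2$. Let $s=s_m$, which is the largest of the $s_k$. Then $G_m\le\beta_s^{2K}$ everywhere, so
\[
|Y|/M\ge\tfrac12\beta_s^{-2K}.
\]

\noindent\textbf{(Part III: The cost of covering $Y$.)} Let $i\in Y$. It lies in some $S_j$, say with $j\in J_k$. Since $G_m(i)>0$, we have $x_{g_k}(i)\in P_{s_k}$. Since $S_j$ avoids $T(p_j,g_k)$, it follows that $p_j(i)\ge\beta_{s_k}$, that is, $\varphi^{p_j}_{s_k}(i)=0$. Therefore $\varphi^{p_j}_{t_k}(i)\le\Delta(i)<1/2$. As $t_k\ge t_m\ge s+1$, this means
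\[
p_j(i)>\beta_{t_k}/2\ge\beta_s^{3K}/2.
\]
Summing over $i\in Y$,
\[
\sum_{j=1}^K\ip{p_j}{\one_{S_j}}\ge\frac{\beta_s^K}4\ge\frac{16^K}4>K^2.
\]
But each of the $K$ terms on the left is at most $K$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Giving all goods to the second buyer shows that $\OPT\ge K$, by Lemma~\ref{lem:second}. Fix any prices $p$. The first buyer contributes at most $1$ to the welfare, by~\eqref{eq:small}. The second buyer's bundle $S$ has non-negative utility, so it costs at most $v_2(S)\le K$. In the event of Lemma~\ref{lem:first}, $S$ also avoids $T(p,h)$ for a regular pair $(p,h)$. Then $S$ is light, and $v_2(S)\le1$. The opposite event has probability at most $1/K$. So the expected welfare is at most $1+1+K\cdot\frac1K=3$.

The same bound holds for random prices, by averaging. For the last statement of the theorem, take the largest $K$ whose $M_0$ is at most $M$.
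\end{proof}

In this market $\OPT\le K+1$. A seller who may discriminate obtains welfare $K$ by quoting prohibitive prices to the first buyer and zero prices to the second.

\section{Extension: The Optimal Factor for XoS Buyers}\label{sec:xos}

For XoS buyers, the polynomial-time mechanism of~\cite{Sekar} loses one factor of $2$ in computing an allocation and another in pricing it. For unit supply, the first loss can be avoided by pricing a fractional allocation~\cite{DFKL}. Target profits let us do the same under production costs.

\begin{theorem}\label{thm:xos}
Suppose that the buyers are XoS, the costs are convex, and each $F_j$ has an explicit finite support. With value, demand and XoS queries, one can compute in polynomial time prices and integer caps whose OTF mechanism has expected welfare at least $\OPT/2$ under every arrival rule.
\end{theorem}

The factor $2$ is the best possible already for one copy of one good~\cite{FGL}.

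\begin{proof}
Consider the following linear program. It has variables $x_{j,v,S}\ge0$ for $v$ in the support of $F_j$, and $y_{i,n}\ge0$ for $0\le n\le N$ with $C_i(n)<\infty$.
\begin{gather*}
\max\ \sum_{j,v,S}x_{j,v,S}\,v(S)-\sum_{i,n}y_{i,n}C_i(n)\qquad\text{subject to}\\
\sum_Sx_{j,v,S}=F_j(v)\ \ \forall j,v,\qquad\sum_ny_{i,n}=1\ \ \forall i,\qquad\sum_{j,v}\sum_{S\ni i}x_{j,v,S}\le\sum_nn\,y_{i,n}\ \ \forall i.
\end{gather*}
The distribution of the optimal allocation gives a feasible solution of value $\OPT$. The dual has polynomially many variables, and demand queries separate its constraints. So the ellipsoid method finds an optimal primal solution of polynomial support.

Let $o_{v,S}$ be a clause that attains $v(S)$, and set
\[
SW_i=\sum_{j,v}\sum_{S\ni i}x_{j,v,S}\,o_{v,S}(i)-\sum_ny_{i,n}C_i(n),\qquad z_i=\tfrac12(SW_i)^+.
\]
Then $z(\I)\ge\OPT/2$. Fix $T\subseteq\I$ and let $G=\{i\notin T:z_i>0\}$. Buyer $j$ with valuation $v$ could draw $S$ with probability $x_{j,v,S}/F_j(v)$ and buy $S\cap G$. By the last constraint of the program and Lemma~\ref{lem:single}(a),
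\[
U(z,T)\ge\sum_{i\in G}\Big(\sum_{j,v}\sum_{S\ni i}x_{j,v,S}\,o_{v,S}(i)-\sum_ny_{i,n}\,n\,p_i(z_i)\Big)\ge\sum_{i\in G}(SW_i-z_i)=z(\I\setminus T).
\]
Thus $\Phi(z,T)\ge z(\I)$ for every $T$, and Lemma~\ref{lem:welfare} completes the proof.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AHLNVW} Y.~Anbalagan, H.~Huang, S.~Lovett, S.~Norin, A.~Vetta, and H.~Wu. Large supports are required for well-supported Nash equilibria. APPROX 2015. arXiv:1504.03602.
\bibitem{AKS} S.~Assadi, T.~Kesselheim, and S.~Singla. Improved truthful mechanisms for subadditive combinatorial auctions: Breaking the logarithmic barrier. SODA 2021. arXiv:2010.01420.
\bibitem{BHKKO} K.~Banihashem, M.~Hajiaghayi, D.~R. Kowalski, P.~Krysta, and J.~Olkowski. Power of posted-price mechanisms for prophet inequalities. SODA 2024.
\bibitem{BGMS} A.~Blum, A.~Gupta, Y.~Mansour, and A.~Sharma. Welfare and profit maximization with production costs. FOCS 2011. arXiv:1110.4992.
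\bibitem{CDHW} S.~Chawla, T.~Dang, Z.~Huang, and Y.~Wang. Multi-unit combinatorial prophet inequalities. arXiv:2505.16054, 2025.
\bibitem{CC} J.~Correa and A.~Cristi. A constant factor prophet inequality for online combinatorial auctions. STOC 2023.
\bibitem{CZ} A.~Cristi and J.~Zhang. The optimal competitive ratio for subadditive online combinatorial auctions is less than 1/2. arXiv:2611.24920, 2026.
\bibitem{DFKL} P.~D\"utting, M.~Feldman, T.~Kesselheim, and B.~Lucier. Prophet inequalities made easy: Stochastic optimization by pricing non-stochastic inputs. FOCS 2017. arXiv:1612.03161.
\bibitem{DKL} P.~D\"utting, T.~Kesselheim, and B.~Lucier. An $O(\log\log m)$ prophet inequality for subadditive combinatorial auctions. FOCS 2020. arXiv:2004.09784.
\bibitem{FGL} M.~Feldman, N.~Gravin, and B.~Lucier. Combinatorial auctions via posted prices. SODA 2015. arXiv:1411.4916.
\bibitem{Huang} Z.~Huang. How many prices suffice? Pricing in multi-unit combinatorial prophet inequalities. arXiv:2611.35365, 2026.
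\bibitem{HK} Z.~Huang and A.~Kim. Welfare maximization with production costs: A primal dual approach. SODA 2015. arXiv:1411.4384.
\bibitem{KMRS} T.~Kroll, C.~MacRury, R.~Reiffenh\"auser, and S.~M. Sundaram. An efficient 1/4-competitive prophet inequality for subadditive combinatorial allocations. arXiv:2612.11643, 2026.
\bibitem{MNP} C.~MacRury, R.~Neogi, K.~Pashkovich, S.~Singla, S.~M. Sundaram, and C.~Swamy. Efficient algorithms for online subadditive combinatorial allocations. arXiv:2610.09050, 2026.
\bibitem{NN} J.~Naor and M.~Naor. Small-bias probability spaces: Efficient constructions and applications. \emph{SIAM Journal on Computing}, 22(4), 1993.
\bibitem{Sekar} S.~Sekar. Posted pricing sans discrimination. arXiv:1609.06844, 2016.
\bibitem{Zhang} H.~Zhang. Improved prophet inequalities for combinatorial welfare maximization with (approximately) subadditive agents. ESA 2020.
\end{thebibliography}

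\appendix
\section{Proofs from Section~\ref{sec:lower}}

Digraphs with the girth and domination properties of Lemma~\ref{lem:digraph} were obtained in~\cite{AHLNVW} from a theorem of Haight in additive number theory. We give a direct construction because we need a bound on the number of vertices.

\begin{proof}[Proof of Lemma~\ref{lem:digraph}]
A vertex is a tuple $u=(u_0,\dots,u_{K-1})$ of subsets of $\{1,\dots,\ell^{K+1}\}$ with $|u_0|=1$ and $|u_r|\le\ell^r$ for all $r$. There are at most $2^{K\ell^{K+1}}$ vertices. We draw an arc $u\to u'$ when
\[
u'_r\subseteq u_{r+1}\ \text{ for }0\le r\le K-2,\qquad\text{and}\qquad u_0\cap(u'_0\cup\dots\cup u'_{K-1})=\emptyset.
\]

Let $J$ be a set of at most $\ell$ vertices, and put $u_{r+1}=\bigcup_{u'\in J}u'_r$ for $0\le r\le K-2$. Then $|u_{r+1}|\le\ell^{r+1}$. The members of $J$ use at most $\ell+\ell^2+\dots+\ell^K<\ell^{K+1}$ elements in all, so we can let $u_0$ consist of an unused element. Then $J\subseteq\Gamma(u)$.

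Finally, suppose that $u^0\to u^1\to\dots\to u^k=u^0$ is a closed walk with $1\le k\le K$. Then $u^0_0=u^k_0\subseteq u^{k-1}_1\subseteq\dots\subseteq u^1_{k-1}$. Since $u^0_0$ is non-empty, this contradicts the arc $u^0\to u^1$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:bias}]
Choose all coordinates of all goods independently and uniformly. By Hoeffding's inequality, a given non-trivial character violates (a) with probability at most $2\exp(-\varepsilon^2M/2)$. There are at most $(|H|2^b)^{2K+2}$ characters of degree at most $2K+2$. By a union bound, (a) holds with positive probability once $M\ge M_0$, where
\[
M_0=O\big(\varepsilon^{-2}K(b+\log Q+K\ell^{K+1})\big)=B^{O(K^2)}.
\]

We deduce (b) from (a). Let $g=\frac1n\sum_r\pm\chi_r$, with signs chosen so that $\ip fg=\frac1n\sum_r|\ip{f}{\chi_r}|$. The product of two different $\chi_r$ is a non-trivial character of degree at most $2K+2$, so $\ip gg\le1/n+\varepsilon$. Since $\ip ff\le1$, the Cauchy--Schwarz inequality gives (b).
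\end{proof}

\end{document}
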